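\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{observation}{Observation}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]

\newcommand{\cfl}{\textup{\textsc{Cfl}}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\pE}{\widetilde{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\st}[1]{\langle #1\rangle}
\newcommand{\geK}{\geq_{\K}}
\newcommand{\leK}{\leq_{\K}}
\allowdisplaybreaks

\title{A Compact Linear Program for Capacitated Facility Location\\ via Fingerprinting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

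\begin{abstract}
Metric capacitated facility location (\cfl) can be approximated within a constant factor. However, the linear programming relaxation known to have a constant integrality gap has exponential size and is not known to be solvable in polynomial time. A series of lower bounds has suggested that no compact relaxation has a constant gap.

We show that one does, if its constraints may depend on the distances. Given the metric, the capacities and the demands, we write down in deterministic polynomial time a linear program whose integrality gap is at most $256$ for \emph{every} vector of opening costs. Each of its feasible points can be rounded in polynomial time. Capacities are hard and non-uniform, and all numbers may be given in binary. For relaxations written for a given metric, this answers the question of An, Singh and Svensson whether a polynomial-time solvable LP gives a constant approximation for \cfl. Our formulation belongs to a class in which, by a theorem of Kolliopoulos and Moysoglou, a constant gap for all metrics at once requires exponential size.

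The program is obtained by a lift-and-project procedure that conditions on short linear fingerprints of the set of open facilities. We prove that such a program can locate the first place where a solution differs from an arbitrary reference set, and can certify its own probability of error.
\end{abstract}

\section{Introduction}

A basic question in combinatorial optimization is which problems can be approximated by linear programs of polynomial size. Yannakakis \cite{Ya91} made it precise through \emph{extended formulations (EFs)}, which may use auxiliary variables, and Braun et al.\ \cite{BFPS12} extended the framework to approximation. The best-known results are negative: the traveling salesman polytope \cite{FMPTW12} and the matching polytope \cite{Ro14} have no compact EF. The second example shows that an efficient algorithm need not come with a small linear program.

On the positive side, communication protocols can be turned into EFs \cite{Ya91,FFGT15}. Bazzi et al.\ \cite{BFHS18} used this connection to obtain a relaxation of quasi-polynomial size and gap $2+\eps$ for min-knapsack; see also \cite{FHW21}. The protocols in these constructions must compute slacks exactly, at least in expectation. Ordinary bounded-error protocols do not have this property.

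In the \emph{metric capacitated facility location} problem (\cfl), a set $F$ of facilities and a set $C$ of clients lie in a metric space with distances $c$. Facility $i$ has an opening cost $f_i$ and a capacity $U_i$, and client $j$ has a demand $d_j$. One must open some facilities and split every demand among them without exceeding a capacity. Sending a unit from $j$ to $i$ costs $c_{ij}$, and the total cost is to be minimized. Local search gives a constant factor \cite{PTW01}, and a factor of $5$ in its refined form \cite{BGG12}. The natural LP has a constant gap when all opening costs are equal \cite{LSS12}, but its gap is unbounded in general. Finding a good relaxation is Open Problem 5 in the book of Williamson and Shmoys \cite{WS11}.

An, Singh and Svensson \cite{ASS17} gave a relaxation with gap at most $288$, and Kao \cite{Kao21} improved the analysis to $9.0927$. This relaxation has exponentially many constraints, and no polynomial-time separation procedure is known for it. It is used inside the ellipsoid method, by a procedure that either rounds the current point or cuts it off. Recent work on capacitated problems continues to rely on this round-or-cut approach \cite{DL26}. An, Singh and Svensson asked whether some other LP relaxation can be solved in polynomial time and yields a constant approximation.

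The evidence on compact relaxations has been discouraging. Kolliopoulos and Moysoglou showed that the gap of the natural LP survives the flow-cover inequalities and a linear number of Sherali-Adams levels \cite{KM14}. In \cite{KM15} they noted that no compact EF was known to achieve even a gap of $o(|F|)$. They proved that this gap requires size $2^{\Omega(|F|)}$ for every EF with a \emph{mixed linear section}, that is, every EF whose auxiliary variables can be taken to be affine in the assignment once the open facilities are fixed. In their theorem a single formulation has to serve all metrics, and each of the hard objective functions uses a different metric.

\subsection{Our contribution}

We prove that for each metric there is a compact relaxation with constant gap.

\medskip
\noindent\textbf{Main result} (Theorem~\ref{thm:main}). \emph{From $(c,U,d)$ one can construct in deterministic polynomial time an extended relaxation of the \cfl\ polytope whose integrality gap is at most $256$ for all opening costs $f\geq 0$. Every feasible point can be rounded within this factor in polynomial time.}
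\medskip

Some independence from the objective function is needed for such a statement to have content. Otherwise one could run local search and add the constraint that the cost is at least a fifth of the value found. Our program does not see the opening costs. As a result each of its points, after scaling by $256$, dominates a convex combination of integer solutions in every opening variable and in connection cost (Corollary~\ref{cor:dom}). The case of one client and zero distances is min-knapsack in the model of \cite{BFHS18}. The main difficulty lies in the metric, and to our knowledge the theorem is new even for unit demands and uniform capacities. Our formulation has a mixed linear section, so by \cite{KM15} no formulation of its kind can avoid the dependence on $c$ (Observation~\ref{obs:section}).

The idea is as follows. Let $A$ be the set of facilities that a fractional solution opens substantially, and let $O$ be the open set of an integer solution. Any Lipschitz function on the metric space gives a lower bound on the connection cost of $O$. The functions that rule out bad fractional solutions behave like the distance to $O\setminus A$. To evaluate that distance one must solve set disjointness, the standard obstacle to small EFs. We use the distance to the \emph{symmetric difference} of $O$ and $A$ instead. Finding its nearest element means finding the first position where two strings differ, which takes only logarithmic randomized communication \cite{FRPU94}.

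This leaves three difficulties. First, a protocol that errs is useful only if the linear program itself certifies that errors are rare. We introduce \emph{parity relaxations}, which multiply constraints by indicators of affine subspaces of logarithmic codimension over $\mathbb{F}_2$. Theorem~\ref{thm:selector} shows that at polynomial size they find first differences with certified error $1/\log^3 n$. Second, a facility of $A\setminus O$ now lowers the Lipschitz function although nobody pays for it. We add offsets, depending on capacity and location, so that its unused capacity makes up for the loss. Third, the error is far too large to be multiplied by a capacity or by an aspect ratio. We therefore build the function from the clusters of a tree embedding. The $O(\log n)$ distortion of the tree then affects only the error terms.

Several ingredients come from earlier work. The lifting follows Sherali and Adams \cite{SA90}, and lifting by more general subsets of the cube was studied by Bienstock and Zuckerberg \cite{BZ04}. Our fingerprints are low-degree extensions \cite{BFLS91}, analyzed one level at a time as in the sum-check protocol \cite{LFKN92}. We also use the Karchmer-Wigderson walk down a circuit \cite{KW90}, which was connected to EFs in \cite{Hr12,BFHS18,FHW21}. As in \cite{BFHS18}, we apply it to the large capacities with a coarse grid of thresholds. The passage through a semi-integral solution is from \cite{ASS17}, and the last rounding step is a variant of those in \cite{AMMP02,Kao21}.

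\section{Preliminaries}\label{sec:prelim}

Capacities and demands are positive integers, and the total capacity is at least the total demand. The distances form a rational metric $c$ on $V=F\cup C$, in which distinct points may be at distance zero. Let $n$ be the encoding length of $(c,U,d)$. By padding we may assume that $n$ exceeds any given absolute constant, that $|V|\leq n$, and that the total capacity is at most $2^n$. All hidden constants are absolute. Throughout,
\[
\eps=1/\log^3 n .
\]
We write $[\,\cdot\,]$ for the indicator of a statement, and $U(S)$, $d(S)$, etc.\ for sums over the facilities or clients in a set $S$.

The variable $x_{ij}$ is the amount of demand that $j$ sends to $i$. Put $L_i=\sum_j x_{ij}$ and $c(x)=\sum_{i,j}c_{ij}x_{ij}$, and use the latter notation for other metrics too. The \cfl\ polytope $P$ is the convex hull of the \emph{integer solutions}, the pairs $(x,y)$ with $y\in\{0,1\}^F$ and
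\begin{equation}\label{eq:natural}
x_{ij}\geq 0,\qquad \sum_{i\in F}x_{ij}=d_j,\qquad L_i\leq U_iy_i\qquad(i\in F,\ j\in C).
\end{equation}
An \emph{extended relaxation} is a linear system whose projection $Q$ to the variables $(x,y)$ contains $P$. It is \emph{$\rho$-approximate} if $\min_P\,(f^Ty+c(x))\leq\rho\min_Q\,(f^Ty+c(x))$ for all $f\geq0$. This is the notion of \cite{BFPS12}, with the pairs $(f,c)$, $f\geq 0$, as the admissible objective functions.

We use two known results. Recall that an ultrametric satisfies $T_{uv}\leq\max\{T_{uw},T_{wv}\}$.

\begin{proposition}[\cite{FRT04}, with \cite{CCGGP98}]\label{prop:frt}
One can compute in deterministic polynomial time a probability distribution on polynomially many ultrametrics $T\geq c$ on $V$, such that the expectation of $T_{uv}$ is $O(\log n)\,c_{uv}$ for all $u,v\in V$.
\end{proposition}

\begin{proposition}[carry-save addition \cite{Wa64}]\label{prop:circuit}
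Given $R\subseteq F$ and an integer $\theta$ of $O(n)$ bits, one can construct in polynomial time a Boolean circuit of fan-in two and depth $O(\log n)$ that computes $[\sum_{k\in R}U_ky_k>\theta]$ from the inputs $y_k$, $k\in R$.
\end{proposition}

These circuits need not be monotone. We regard constants as gates without inputs, and the output of a circuit is always a gate.

A \emph{base system} consists of \eqref{eq:natural}, the inequality $1\geq 0$, and the following description of polynomially many circuits of fan-in two and depth $O(\log n)$ on the inputs $y$. Each gate has a binary variable. For each inconsistent assignment to a gate and its inputs, there is a linear inequality saying that the Hamming distance from that assignment is at least $1$. We also allow polynomially many further valid linear inequalities. The vector of all binary variables, including $y$, is denoted by $\xi$.

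A \emph{fingerprint} is an $\mathbb{F}_2$-linear function of $\xi$ with $O(\log n)$ output bits. Fix a family of polynomially many fingerprints that includes the single coordinates of $\xi$. An \emph{atom} is the indicator that a given fingerprint of the family takes a given value. We view atoms as real functions on the whole Boolean cube. Let $\K^s$ be the cone generated by products of $s$ atoms, and let $\K=\K^1$. Every nonnegative function of a single fingerprint lies in $\K$. In particular, $1-h\in\K$ for an atom $h$. By telescoping, $1-h\in\K^s$ when $h$ is a product of $s$ atoms.

\begin{definition}
The \emph{parity relaxation} of a base system and a family of fingerprints is the set of linear functionals $\pE$, defined on the span of the functions $h(\xi)\alpha(x,\xi)$ with $h\in\K^5$ and $\alpha$ affine, such that
\[
\pE[1]=1,\qquad \pE[h\alpha]\geq0\quad\text{for all $h\in\K^5$ and all base inequalities $\alpha\geq0$}.
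\]
The projection of $\pE$ is the point $(\bar x,\bar y)=(\pE[x],\pE[y])$.
\end{definition}

This is a linear program that can be written down in polynomial time. It suffices to impose the constraints for the polynomially many products of five atoms. Each such product is a product of $O(\log n)$ factors $(1\pm\chi)/2$, where $\chi$ is a Fourier character of the cube. So $h\alpha$ expands into polynomially many of the linearly independent functions $\chi$ and $\chi x_{ij}$, and the values of $\pE$ on these are the variables of the program. Evaluation at an integer solution, with the correct gate values, is a feasible functional. Hence a parity relaxation is an extended relaxation of $P$.

\section{The expressive power of parity relaxations}\label{sec:power}

Fix a reference set $A\subseteq F$. The fingerprints will not depend on it. Let $\delta_k=1-y_k$ for $k\in A$ and $\delta_k=y_k$ for $k\notin A$. Thus $\delta_k$ indicates that $y$ differs from the reference at $k$.

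\begin{definition}
An \emph{experiment} is a finite family of functions in $\K$, called its \emph{outcomes}, whose sum is $1$. An outcome $\phi$ may be labeled with a facility $k$, provided that $\phi\delta_k=\phi$. We then say that it \emph{finds} $k$.
\end{definition}

We use three kinds of experiments. The \emph{reading} of $k$ has the outcomes $\delta_k$, which finds $k$, and $1-\delta_k$.

Next, consider a circuit of the base system with output variable $z$. Call the values of its nodes at $y=\mathbf 1_A$ the reference values, and suppose that the reference value of $z$ is $0$. The \emph{test} of $z$ is the following decision tree. If $z=0$, stop. Otherwise start at the output gate, read its inputs, move to the first input that differs from its reference value, and repeat. If the walk reaches a variable $y_k$, it finds $k$. If it reaches a gate none of whose inputs differs, that gate is inconsistent with its inputs, and we call the outcome a \emph{fault}. For each path of gates that starts at the output, take as a fingerprint the list of the variables of these gates and of their inputs. There are polynomially many such \emph{path fingerprints}. When they belong to the family, every outcome of the test is an atom.

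The third kind of experiment looks for the first difference in a given linear order $\prec$ on $F$. We extend $\prec$ by a last element $\bot$.

\begin{theorem}\label{thm:selector}
For every linear order $\prec$ on $F$ one can list, in polynomial time, fingerprints with the following property. If they belong to the family, then for every $A\subseteq F$ there is an experiment $(\phi_k)_{k\in F\cup\{\bot\}}$ in which $\phi_k$ finds $k$ for each $k\in F$, and
\begin{equation}\label{eq:selector}
\eps+n(1-\delta_i)-\sum_{k\succ i}\phi_k\ \in\ \K\qquad\text{for all } i\in F.
\end{equation}
\end{theorem}

We call this experiment the \emph{selector} for $\prec$. Condition \eqref{eq:selector} certifies that a difference at $i$ is skipped with probability at most $\eps$.

\begin{proof}
Let $b=\lceil\sqrt{\log n}\,\rceil$ and $\Delta=\lceil\log n/\log b\rceil$, and let $q$ be the least power of two with $q\geq2\Delta^2b^2/\eps$. Then $\log q=O(\log\log n)$ and $(\Delta+b)\log q=O(\log n)$. Place the facilities from left to right, in the order $\prec$, at the leaves of a complete $b$-ary tree of height $\Delta$. Any remaining leaves are dummies. We also write $\prec$ for the left-to-right order on nodes of equal height.

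A \emph{seed} is a vector $(r_1,s_1,\ldots,r_\Delta,s_\Delta)\in\mathbb{F}_q^{2\Delta}$. Given a seed, let $H_k=\delta_k\in\mathbb{F}_q$ at the leaf of facility $k$, and let $H=0$ at a dummy. For a node $v$ of height $t\geq1$ with children $w_0,\ldots,w_{b-1}$, put
\[
H_v=\sum_{l<b}r_t^{\,l}H_{w_l},\qquad G_{w_p}=\sum_{l<p}s_t^{\,l}H_{w_l}\quad(0\leq p<b).
\]
Define $I_{\rm root}=[H_{\rm root}\neq0]$, and $I_w=I_v\,[H_w\neq0]\,[G_w=0]$ for each child $w$ of $v$.

For each seed and each node $v$, list the values $H$ and $G$ along the path from the root to $v$, and the values $H$ at the children of $v$. The list has $O(\log n)$ bits. It is $\mathbb{F}_2$-linear in $\delta=y+\mathbf 1_A$, so it is a fingerprint independent of $A$, plus a constant. There are polynomially many seeds and nodes, and these are the fingerprints of the theorem.

Write $h\geK h'$ if $h-h'\in\K$, and let $\avg$ denote the average over all seeds. We claim that for every node $v$ of height $t\geq1$ and every child $w^*$ of $v$,
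\begin{align}
\sum_wI_w&\geK I_v, & \sum_{w\preceq w^*}I_w&\geK I_v-[H_{w^*}=0],\label{eq:down}\\
\avg\sum_wI_w&\leK(1+b^2/q)\avg I_v, & \avg\,[H_v=0]&\leK\avg\,[H_{w^*}=0]+b/q,\label{eq:avg}
\end{align}
where $w$ ranges over the children of $v$.

Both sides of each relation in \eqref{eq:down} are functions of the list of $v$, so it is enough to check them pointwise. If $I_v=1$, then $H_v\neq0$, so some child has $H_w\neq 0$. The first such child has $G_w=0$ and hence $I_w=1$. This proves both relations.

For the first relation in \eqref{eq:avg}, fix the whole seed except $s_t$. The list of $v$ does not depend on $s_t$, and it determines $I_v$ and the average of $\sum_wI_w$ over $s_t$. For each child $w$ after the first one with a nonzero value of $H$, the value $G_w$ is a nonzero polynomial in $s_t$ of degree less than $b$. It vanishes with probability at most $b/q$. This gives the inequality pointwise, and hence in $\K$. Now average over the rest of the seed. For the second relation, fix the whole seed except $r_t$. The values $H$ at the children do not depend on $r_t$. If $H_{w^*}\neq0$, then $H_v$ is a nonzero polynomial in $r_t$ of degree less than $b$. The same argument applies.

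Let $\zeta=(1+b^2/q)^{-\Delta}$. Put $\phi_k=\zeta\avg I_k$ for $k\in F$, and $\phi_\bot=1-\sum_{k\in F}\phi_k$. For $k\in F$ we have $\phi_k\in\K$ and $\phi_k\delta_k=\phi_k$. Applying the first relation of \eqref{eq:avg} level by level gives $\sum_{k\in F}\phi_k\leK\avg I_{\rm root}\leK1$. Thus $\phi_\bot\in\K$.

Finally, fix $i\in F$ and let $v_t$ be its ancestor of height $t$. Let $J_t$ be the sum of $I_v$ over the nodes $v\preceq v_t$ of height $t$. By \eqref{eq:down}, $J_{t-1}\geK J_t-[H_{v_{t-1}}=0]$, and so
\[
J_0\geK1-\sum_{t=0}^{\Delta}[H_{v_t}=0].
\]
By \eqref{eq:avg}, $\avg\,[H_{v_t}=0]\leK(1-\delta_i)+tb/q$. Therefore
\[
\sum_{k\preceq i}\phi_k=\zeta\avg J_0\ \geK\ \zeta(1-\Delta^2b/q)-\zeta(\Delta+1)(1-\delta_i).
\]
Since $\zeta\geq1-\Delta b^2/q$, the constant term is at least $1-\eps$. Also $\zeta(\Delta+1)\leq n$. This gives \eqref{eq:selector}.
\end{proof}

\section{A method for analyzing parity relaxations}\label{sec:method}

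A feasible functional need not be an expectation over integer solutions. We show that it nevertheless behaves almost like one, as long as only a few experiments are considered at a time.

A \emph{state} is a linear functional $E$ on the span of $\K^4$ such that $E[1]=1$, $E$ is nonnegative on $\K^4$, and $E[\phi h]=0$ for every fault $\phi$ and every $h\in\K^3$.

\begin{lemma}\label{lem:state}
Let $\pE$ be feasible, and let $\omega$ be a member of $\K$ or a variable $x_{ij}$. If $\pE[\omega]>0$, then $h\mapsto\pE[\omega h]/\pE[\omega]$ is a state. Otherwise $\pE[\omega h]=0$ for all $h\in\K^4$.
\end{lemma}

\begin{proof}
If $h$ is a product of four atoms, then $h$ and $1-h$ lie in $\K^4$, so $0\leq\pE[\omega h]\leq\pE[\omega]$. It remains to consider a fault $\phi$. The base inequality $\alpha\geq0$ that excludes its inconsistent assignment satisfies $\phi\alpha=-\phi$. Hence $\pE[\phi h]=0$ for all $h\in\K^4$. The numbers $\pE[\phi hx_{ij}]$, $i\in F$, are nonnegative and sum to $d_j\pE[\phi h]$, so they vanish too.
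\end{proof}

We call this the state \emph{conditioned on $\omega$}. Taking $\omega=1$ shows that $\pE$ itself is a state.

A \emph{run} is a sequence of at most three experiments, each of which may be chosen according to the earlier outcomes. In a state $E$, the probability of a sequence of outcomes is defined as the value of $E$ on their product. This is a probability distribution. An experiment whose outcome is not used for later choices can be deleted without changing the joint distribution of the others. Let $D$ be the set of facilities found in the run. The run is \emph{coherent} if it has no fault and each of its selectors returns the first element of $D$ in its own order. The first element of the empty set is $\bot$.

\begin{lemma}\label{lem:coherent}
In every state, a run is coherent with probability at least $1-6\eps$.
\end{lemma}

\begin{proof}
Faults have probability zero. Let $h$ be a product of at most three outcomes, one of which finds $i$. Then $h(1-\delta_i)=0$. Multiplying \eqref{eq:selector} by $h$ gives, for any selector,
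\begin{equation}\label{eq:miss}
E\Big[h\sum_{k\succ i}\phi_k\Big]\leq\eps\,E[h].
\end{equation}
Fix a position $t\leq3$. Whenever the $t$-th experiment is a selector, perform it a second time at the end of the run. Since $E$ is nonnegative on $\K^4$, we still have a probability distribution. Let $k$ and $k^*$ be the results of the first and second copy. Let $k'$ be the first element, in the order of this selector, of the set $D$ found by the original run. Then $k'\preceq k$. If $k'\neq k$, then $k'\prec k^*$ or $k^*\prec k$.

The event $k'\prec k^*$ has probability at most $\eps$, by \eqref{eq:miss} with $h$ the product of the original outcomes. For the event $k^*\prec k$, first sum over the experiments between the two copies. Then apply \eqref{eq:miss} with $h$ the product of $\phi_{k^*}$ and the first $t-1$ outcomes. This event also has probability at most $\eps$. A union bound over $t$ completes the proof.
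\end{proof}

\begin{definition}
A \emph{statistic} is a real function $\Phi$ of a set $D\subseteq F$, together with a set of at most three orders for which selectors are available, such that $\Phi(D)$ depends only on the first elements of $D$ in these orders. Let $\|\Phi\|=\max_D|\Phi(D)|$. In a given state, $\st{\Phi}$ denotes the expectation of $\Phi(D)$ in the run that consists of the selectors for these orders.
\end{definition}

When a statistic is given by a formula in other statistics, its orders are all those that occur in the formula.

\begin{corollary}\label{cor:rule}
The following hold in every state.
\begin{enumerate}
\item[(i)] If the experiments of a run are fixed in advance and include the selectors of $\Phi$, then the expectation of $\Phi(D)$ in this run is within $12\eps\|\Phi\|$ of $\st{\Phi}$.
\item[(ii)] Suppose that $\Phi_1,\ldots,\Phi_s$ use at most three orders in total, and that $\sum_t\Phi_t(D)\geq0$ for all $D\subseteq F$. Then $\sum_t\st{\Phi_t}\geq-12\eps\sum_t\|\Phi_t\|$.
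\end{enumerate}
\end{corollary}

\begin{proof}
Let $D'\subseteq D$ be the set found by the selectors of $\Phi$. The expectation of $\Phi(D')$ is $\st{\Phi}$. In a coherent run $D'$ and $D$ have the same first elements in the orders of $\Phi$, so $\Phi(D')=\Phi(D)$. This gives (i). For (ii), run the selectors of all the orders and apply (i) to each term.
\end{proof}

We use part (ii) for identities as well, by applying it with both signs. Its error depends on the norms of the individual terms. We will therefore group terms so that each one is small.

\section{A compact relaxation with constant gap for \cfl}\label{sec:cfl}

\centerline{\hrulefill\ \textsc{Construction of $\mathcal R(c,U,d)$}\ \hrulefill}
\smallskip

\noindent\emph{Clusters.} Compute the ultrametrics of Proposition~\ref{prop:frt}. For each of them, say $T$, and each $\ell\in\mathbb{Z}$, the \emph{clusters of level $\ell$} are the classes of the equivalence relation $30\,T_{uv}\leq2^\ell$ on $V$.

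\smallskip
\noindent\emph{Base system.} Consider every cluster $S$, every set of the form $R=\{k\in S\cap F:U_k\geq r\}$, and every nonnegative number $\theta=d(S)+s2^t$ with integers $|s|\leq2n^2$ and $0\leq t\leq n$. Include the circuit of Proposition~\ref{prop:circuit} for $(R,\theta)$, with output variable $z_{R,\theta}$, and the valid inequality
\begin{equation}\label{eq:threshold}
\sum_{k\in R}U_ky_k\leq\theta+2^nz_{R,\theta}.
\end{equation}

\noindent\emph{Orders.} For $u\in V$ and real $\kappa>0$, let $\prec_{\kappa,u}$ sort the facilities $k$ by increasing $\kappa/U_k+8c_{ku}$, with ties broken by index.

\smallskip
\noindent\emph{Lifting.} Take the single coordinates, the path fingerprints of all circuits, and the fingerprints of Theorem~\ref{thm:selector} for all the orders $\prec_{\kappa,u}$. Let $\mathcal R(c,U,d)$ be the resulting parity relaxation.

\noindent\hrulefill
\medskip

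The clusters of one ultrametric form a laminar family, so they comprise fewer than $2n$ distinct sets. For a fixed $u$, the comparison of two facilities changes at no more than one value of $\kappa$. So there are $O(n^2)$ distinct orders $\prec_{\kappa,u}$, and they are easy to list. Hence $\mathcal R(c,U,d)$ is constructed in polynomial time.

The key lemma says that every point of the relaxation is close in cost to a semi-integral solution. In such a solution some facilities are fully open. The others are at most half open, and they satisfy the constraints of the natural LP with respect to the demand that is left for them. The proof is in Section~\ref{sec:key}.

\begin{lemma}\label{lem:key}
Let $(\bar x,\bar y)$ be the projection of a point of $\mathcal R(c,U,d)$. Let $A=\{i:\bar y_i\geq1/256\}$ and $B=F\setminus A$, and put $v_i=128\bar y_i$ for $i\in B$. There is $g\in\mathbb{R}_{\geq0}^{F\times C}$ with $\sum_ig_{ij}=d_j$ for all $j$, with $c(g)\leq32\,c(\bar x)$, and with
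\begin{align}
\sum_jg_{ij}&\leq U_i\quad(i\in A),\qquad\qquad \sum_jg_{ij}\leq v_iU_i\quad(i\in B),\label{eq:cap}\\
g_{ij}&\leq v_i\sum_{k\in B}g_{kj}\quad(i\in B,\ j\in C).\label{eq:spread}
\end{align}
\end{lemma}

The part of $g$ that goes to $B$ can be rounded by known techniques \cite{AMMP02,Kao21}. We include a proof of the version that we need.

\begin{lemma}\label{lem:round}
Let $v\in[0,1/2]^B$ and $g\in\mathbb{R}_{\geq0}^{B\times C}$, and put $e_j=\sum_{i\in B}g_{ij}$. Suppose that $g_{ij}\leq v_ie_j$ and $\sum_jg_{ij}\leq v_iU_i$ for all $i,j$. Given $f\geq0$, one can in polynomial time open a subset of $B$ and assign the demands $e_j$ to it, within the capacities, at total cost at most $2f^Tv+8c(g)$.
\end{lemma}

\begin{proof}
Discard the facilities with $v_i=0$ and the clients with $e_j=0$. Let $a_{ij}=g_{ij}/(2v_i)$, so that $a_{ij}\leq e_j/2$ and $\sum_ja_{ij}\leq U_i/2$. Let $\bar c_j=\sum_ig_{ij}c_{ij}/e_j$. We maintain weights $s_i$, which start at $2v_i\leq1$ and only decrease. Client $j$ is \emph{active} while $r_j=\sum_is_ia_{ij}$ exceeds $e_j/2$. Initially $r_j=e_j$. With sums over the currently active clients, put
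\[
a_i=\sum_ja_{ij},\qquad M_i=\sum_ja_{ij}c_{ij},\qquad K_i=f_i+2M_i+4\sum_ja_{ij}\bar c_j .
\]
While some client is active, open a facility $i$ that minimizes $K_i/a_i$ subject to $s_ia_i>0$. For each active $j$ let
\[
b_{ij}=s_ia_{ij},\qquad b_{kj}=s_ka_{kj}\cdot\frac{(1-s_i)a_{ij}}{r_j-s_ia_{ij}}\quad(k\neq i).
\]
Then $\sum_kb_{kj}=a_{ij}$. Since $a_{ij}<r_j$, the displayed fraction is at most $a_{ij}/r_j\leq2a_{ij}/e_j\leq1$. Let $t_k=\sum_jb_{kj}/a_k$, or $t_k=0$ if $a_k=0$. Then $t_k\leq s_k$ and $t_i=s_i$. Send $\sum_kt_ka_{kj}$ units from each active client $j$ to $i$, and decrease each $s_k$ by $t_k$.

Facility $i$ receives $\sum_kt_ka_k=a_i\leq U_i/2$ units, and it is never chosen again. By the triangle inequality and $s_ka_{kj}\leq g_{kj}$, the shipment costs at most
\[
\sum_kt_kM_k+\sum_{k\neq i}\sum_jb_{kj}(c_{kj}+c_{ij})\ \leq\ \sum_kt_kM_k+2\sum_ja_{ij}\bar c_j+M_i .
\]
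The choice of $i$ gives $K_i\leq\sum_kt_kK_k$. So $f_i$ plus twice the cost of the shipment is at most
\[
\sum_kt_k(K_k+2M_k)\ \leq\ \sum_kt_k\Big(f_k+4\sum_{j\in C}a_{kj}(c_{kj}+\bar c_j)\Big).
\]
Over all iterations the numbers $t_k$ sum to at most $2v_k$, so these bounds sum to at most $2f^Tv+8c(g)$. An active client sends exactly the amount by which $r_j$ decreases. Hence in the end each client has sent at least $e_j/2$. Scaling its shipments by a factor of at most $2$ gives the required assignment.
\end{proof}

\begin{theorem}\label{thm:main}
The linear program $\mathcal R(c,U,d)$ is constructed in deterministic polynomial time and is a $256$-approximate extended relaxation of the \cfl\ polytope. Given opening costs $f\geq0$ and a point $(\bar x,\bar y)$ of its projection, one can find in polynomial time an integer solution of cost at most $256\,(f^T\bar y+c(\bar x))$.
\end{theorem}

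\begin{proof}
Find the assignment $g$ of Lemma~\ref{lem:key} by linear programming. Open $A$, at cost at most $256\sum_{i\in A}f_i\bar y_i$, and keep the part of $g$ that goes to $A$. Since $v_i<1/2$ on $B$, Lemma~\ref{lem:round} applies to the rest of $g$. The total cost is at most $256f^T\bar y+8c(g)\leq256\,(f^T\bar y+c(\bar x))$.
\end{proof}

By integrality of flows, the final assignment can be taken to be integral. In particular, unit demands need not be split.

\begin{corollary}\label{cor:dom}
For every $(\bar x,\bar y)$ in the projection of $\mathcal R(c,U,d)$ there is a point $(x,y)\in P$ with $y\leq256\,\bar y$ and $c(x)\leq256\,c(\bar x)$.
\end{corollary}

\begin{proof}
Otherwise the separation theorem gives $(f,f_0)\geq0$ such that $f^Ty+f_0c(x)>256\,(f^T\bar y+f_0c(\bar x))$ on all of $P$. As $P$ is compact, we may perturb $f_0$ to be positive and then scale it to $1$. This contradicts Theorem~\ref{thm:main}.
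\end{proof}

Once $y$ is fixed, so are the gate values, and the intended values $\chi$ and $\chi x_{ij}$ of our variables are affine in $x$. Together with the lower bound of \cite[Theorem 5.1]{KM15}, whose instances have encoding length polynomial in $|F|$, this gives the following contrast.

\begin{observation}\label{obs:section}
Among extended relaxations of \cfl\ with a mixed linear section, polynomial size suffices for a constant gap on any one metric. A gap of $o(|F|)$ on all metrics at once requires size $2^{\Omega(|F|)}$.
\end{observation}

\section{Proof of Lemma~\ref{lem:key}}\label{sec:key}

Fix a feasible $\pE$ with projection $(\bar x,\bar y)$, and use $A$ as the reference set of all experiments. We first derive prices on $V$ from the best semi-integral solution. We then lower these prices near the differences from $A$, to get a Lipschitz potential. Next we build a copy of the potential inside $\K^3$. The lemma follows by estimating in two ways the drop of this copy along the assignment $x$.

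\subsection{The prices}

Fix $\Lambda>0$. Minimize $c(g)+\Lambda\sum_js_j$ over $g,s\geq0$, subject to \eqref{eq:cap}, \eqref{eq:spread} and $\sum_ig_{ij}+s_j=d_j$ for all $j$. This program is feasible. Let $(g,s)$ be an optimal solution and $\val$ its value. We will show that
\begin{equation}\label{eq:goal}
\val\leq32\,c(\bar x).
\end{equation}
As $\Lambda\to\infty$ this forces $s\to0$, and any limit point of $g$ satisfies the lemma.

Let $p_i\geq0$ be optimal Lagrange multipliers for \eqref{eq:cap}. Let $\mathcal Q$ be the set, possibly empty, of probability vectors $q$ on $B$ with $q_i\leq v_i$ for all $i$. The \emph{price} of $u\in V$ is
\[
\pi_u=\min\Big\{\Lambda,\ \min_{i\in A}\,(p_i+c_{iu}),\ \min_{q\in\mathcal Q}\sum_{i\in B}q_i(p_i+c_{iu})\Big\}.
\]
The function $\pi$ is nonnegative and $1$-Lipschitz. Moreover
\begin{equation}\label{eq:sparse}
\sum_{k\in B:\ p_k+c_{ku}<\pi_u}\bar y_k<\frac1{128}\qquad\text{for all }u\in V,
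\end{equation}
since otherwise some $q\in\mathcal Q$ would be supported on these facilities.

After \eqref{eq:cap} is dualized, the problem splits by clients. Client $j$ divides its demand among the penalty, the facilities of $A$ and the vectors of $\mathcal Q$, and its minimum cost is $d_j\pi_j$. Therefore
\[
\val=\sum_jd_j\pi_j-\sum_{i\in A}U_ip_i-128\,\Pi,\qquad\text{where}\quad\Pi=\sum_{k\in B}\bar y_kU_kp_k .
\]
Let $i\in A$. By complementary slackness, $g_{ij}>0$ implies $\pi_j=p_i+c_{ij}$, and $\sum_jg_{ij}<U_i$ implies $p_i=0$. Since $0\leq\pi_i\leq p_i$ and $\pi_i\geq\pi_j-c_{ij}$, we get $\pi_i=p_i$ in both cases. So for $i\in A$,
\begin{equation}\label{eq:slack}
g_{ij}>0\ \Rightarrow\ \pi_j-\pi_i=c_{ij},\qquad\qquad\sum_jg_{ij}<U_i\ \Rightarrow\ \pi_i=0 .
\end{equation}
From now on $g$ denotes only the part of the assignment that goes to $A$. Put
\[
e_j=d_j-\sum_{i\in A}g_{ij},\qquad w_j=e_j\pi_j+\sum_{i\in A}g_{ij}c_{ij},\qquad W=\sum_jw_j .
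\]
By \eqref{eq:slack}, $W=\sum_jd_j\pi_j-\sum_{i\in A}U_i\pi_i$, that is,
\begin{equation}\label{eq:W}
W=\val+128\,\Pi .
\end{equation}
We may assume that $W>0$. Since $c(g)\leq W$, one of the ultrametrics of Proposition~\ref{prop:frt} satisfies
\begin{equation}\label{eq:tree}
T(\bar x)+T(g)=O(\log n)\,(c(\bar x)+W).
\end{equation}
We fix this $T$ and use only its clusters.

\subsection{The potential}

For $k\in F$ let
\[
N_k=\{j\in C:8c_{kj}<\pi_j\},\qquad\gamma_k=20\,w(N_k).
\]
A difference at $k$ will lower the potential only at the clients in $N_k$, and $\gamma_k$ bounds the resulting loss. If $k$ is a closed facility of $A$, we want to keep its potential at about $\gamma_k/U_k$, so that its unused capacity repays the loss. Our orders allow only an offset $\kappa/U_k$ with one value of $\kappa$ for all $k$. We therefore mix several values of $\kappa$, with weights that vary slowly over $V$.

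Let $\kappa_a=(5/4)^aW/n^2$ for $a=0,\ldots,m$, where $m=O(\log n)$ is the least index with $\kappa_m\geq20W$. For $1\leq a\leq m+1$ let $Z_a=\{k\in F:\gamma_k>\kappa_{a-1}\}$. These sets decrease with $a$, and $Z_{m+1}=\varnothing$. Put $\tau_0(u)=1$. For $a\geq1$ let $\tau_a(u)$ be the point of $[0,1]$ nearest to $2-8c(u,Z_a)/\pi_u$, where $c(u,Z_a)$ is the distance from $u$ to $Z_a$. If $\pi_u=0$ or $Z_a=\varnothing$, let $\tau_a(u)=0$. The weights
\[
\nu_a(u)=\tau_a(u)-\tau_{a+1}(u),\qquad a=0,\ldots,m,
\]
are nonnegative and sum to $1$. For $k\in F$ let
\[
\mu_k=\min\big\{U_k\pi_k,\ \max\{\kappa_a:\nu_a(k)>0\}\big\}.
\]

\begin{claim}\label{cl:weights}
\begin{enumerate}
\item[(i)] $\pi_v\,|\tau_a(u)-\tau_a(v)|\leq11c_{uv}$ for all $a$ and all $u,v\in V$.
\item[(ii)] If $\nu_a(u)>0$, $k\in F$ and $8c_{ku}<\pi_u$, then $\gamma_k\leq\kappa_a$.
\item[(iii)] $\sum_{k\in B}\bar y_k\mu_k\leq3\Pi+\big(\frac{25}{128}+\frac1n\big)W$. In particular, this sum is at most $W$.
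\end{enumerate}
\end{claim}

\begin{proof}
(i) We may assume that $a\geq1$ and $Z_a\neq\varnothing$. Then $\pi_u\tau_a(u)$ is the median of $0$, $\pi_u$ and $2\pi_u-8c(u,Z_a)$, so it is $10$-Lipschitz in $u$. Now write
\[
\pi_v(\tau_a(u)-\tau_a(v))=\big(\pi_u\tau_a(u)-\pi_v\tau_a(v)\big)+(\pi_v-\pi_u)\tau_a(u).
\]

(ii) If $\gamma_k>\kappa_a$, then $k\in Z_{a+1}$. This gives $\tau_{a+1}(u)=1$ and $\nu_a(u)=0$.

(iii) The facilities with $\pi_k\leq3p_k$ contribute at most $3\Pi$. Let $k\in B$ have $p_k<\pi_k/3$, and suppose that $\nu_a(k)>0$ for some $a\geq1$. Then $\tau_a(k)>0$, so there is $k'\in Z_a$ with $8c_{kk'}<2\pi_k$. We have $\kappa_a<\frac54\gamma_{k'}=25\,w(N_{k'})$. Each $j\in N_{k'}$ satisfies
\[
8c_{kj}<2\pi_k+\pi_j\leq3\pi_j+2c_{kj}.
\]
So $c_{kj}<\pi_j/2$, and $p_k<(\pi_j+c_{kj})/3<\pi_j/2$. It follows that every $k\in B$ with $p_k<\pi_k/3$ has
\[
\mu_k\leq\kappa_0+25\sum_jw_j\,[p_k+c_{kj}<\pi_j].
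\]
Multiply by $\bar y_k$, sum over $k$, and apply \eqref{eq:sparse}. The last assertion follows from $\Pi\leq W/128$.
\end{proof}

For $u\in V$ and $D\subseteq F$ define
\[
\Psi_{a,u}(D)=\min\Big\{\pi_u,\ \min_{k\in D}\big(\kappa_a/U_k+8c_{ku}\big)\Big\},\qquad\psi_{a,u}=\nu_a(u)\Psi_{a,u}.
\]
These are statistics with the single order $\prec_{\kappa_a,u}$. The \emph{potential} of $u$ is $\sum_a\psi_{a,u}$, which equals $\pi_u$ when $D=\varnothing$. For each $D$, the value $\Psi_{a,u}$ lies in $[0,\pi_u]$, is nondecreasing in $a$, and is $8$-Lipschitz in $u$. We have
\begin{equation}\label{eq:split}
\psi_{a,u}-\psi_{a,v}=\nu_a(u)(\Psi_{a,u}-\Psi_{a,v})+(\nu_a(u)-\nu_a(v))\Psi_{a,v}.
\end{equation}
By Claim~\ref{cl:weights}(i), the two terms on the right have norms at most $8c_{uv}$ and $22c_{uv}$. So $\psi_{a,u}$ is $30$-Lipschitz in $u$. The next claim shows that summing over $a$ does not cost a factor of $m$.

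\begin{claim}\label{cl:lip}
Let $H$ be a $\{0,1\}$-valued statistic with at most one order. In every state,
\[
\Big|\sum_a\st{H(\psi_{a,u}-\psi_{a,v})}\Big|\leq\big(19\st{H}+O(m\eps)\big)\,c_{uv}.
\]
\end{claim}

\begin{proof}
We use Corollary~\ref{cor:rule}(ii) throughout. Let $P_a=\st{H\Psi_{a,v}}$. By \eqref{eq:split}, the sum in the claim is within $O(m\eps)c_{uv}$ of
\[
\sum_a\nu_a(u)\st{H(\Psi_{a,u}-\Psi_{a,v})}+\sum_a(\nu_a(u)-\nu_a(v))P_a .
\]
The first sum has absolute value at most $(8\st{H}+O(\eps))c_{uv}$. Summation by parts turns the second into $\sum_{a=1}^m(\tau_a(u)-\tau_a(v))(P_a-P_{a-1})$. We have
\[
P_0\geq0,\qquad P_m\leq(\st{H}+O(\eps))\pi_v,\qquad P_a-P_{a-1}\geq-O(\eps)\pi_v .
\]
Hence $\sum_a|P_a-P_{a-1}|\leq(\st{H}+O(m\eps))\pi_v$, and Claim~\ref{cl:weights}(i) completes the proof.
\end{proof}

\subsection{A copy of the potential in the cone}

Evaluating $\psi_{a,u}$ directly with its selector would give an error of order $\eps\pi_u$. This is too large, both for nearby points and for facilities of large capacity. We instead write $\psi_{a,u}$ as a sum of nonnegative layers, one for each cluster containing $u$, and evaluate each layer separately.

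From now on a cluster comes with its level, so the same set may occur at many levels. Let $S_\ell(u)$ be the cluster of level $\ell$ that contains $u$. Choose a point $o(S)$ in each cluster $S$. Let $S$ have level $\ell$, and let $S'\supseteq S$ be the cluster of level $\ell+1$. Define the statistics
\[
\rho_{a,S}=\max\{\psi_{a,o(S)}-2^{\ell+1},\,0\},\qquad\lambda_{a,S}=\rho_{a,S}-\rho_{a,S'},\qquad\psi^{<\ell}_{a,u}=\psi_{a,u}-\rho_{a,S_\ell(u)},
\]
and the set of \emph{heavy} facilities
\[
R_{a,S}=\{k\in S\cap F:\ U_k2^\ell\geq\kappa_a\}.
\]

\begin{claim}\label{cl:layers}
Let $S$ have level $\ell$. The following hold for every $D\subseteq F$.
\begin{enumerate}
\item[(i)] $0\leq\lambda_{a,S}\leq2^{\ell+2}$.
\item[(ii)] If $\lambda_{a,S}(D)>0$, then $D\cap R_{a,S}=\varnothing$, and every $u\in S$ has $\pi_u>2^\ell$ and $\nu_a(u)>0$.
\item[(iii)] $\min\{\psi_{a,u},2^\ell\}\leq\psi^{<\ell}_{a,u}\leq\min\{\psi_{a,u},3\cdot2^\ell\}$ for every $u\in S$.
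\end{enumerate}
\end{claim}

\begin{proof}
A cluster of level $\ell$ has diameter at most $2^\ell/30$, so $\psi_{a,u}$ varies by at most $2^\ell$ on it. Hence $(\psi_{a,o(S)}-2^{\ell+1})-(\psi_{a,o(S')}-2^{\ell+2})$ lies in $[0,2^{\ell+2}]$, which gives (i). For $u\in S$ we also get
\[
\max\{\psi_{a,u}-3\cdot2^\ell,\,0\}\leq\rho_{a,S}\leq\max\{\psi_{a,u}-2^\ell,\,0\},
\]
which is (iii). If $\lambda_{a,S}>0$, then $\rho_{a,S}>0$, so $\psi_{a,u}>2^\ell$ throughout $S$. Now (ii) follows, because $\psi_{a,u}\leq\nu_a(u)\pi_u$, and $\psi_{a,k}\leq\kappa_a/U_k$ for $k\in D$.
\end{proof}

\centerline{\hrulefill\ \textsc{Construction of $\hat\lambda_{a,S}$}\ \hrulefill}
\smallskip

\noindent Let $R=R_{a,S}$ and $\beta=U(A\cap R)-d(S)$. Among the thresholds of the base system for $S$, choose $\theta$ with
\begin{equation}\label{eq:theta}
U(A\cap R)\leq\theta\leq U(A\cap R)+|\beta|/n^2 .
\end{equation}
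If $|\beta|\leq2n^2$, take $\theta=d(S)+\beta$. Otherwise first round $\beta$ up to a multiple of $2^t$, where $n^2\leq|\beta|/2^t<2n^2$. Let $(\phi_k)$ and $(\phi'_k)$ be the selectors for $\prec_{\kappa_a,o(S)}$ and $\prec_{\kappa_a,o(S')}$. Define
\[
\hat\lambda_{a,S}=(1-z_{R,\theta})\sum_{k,k'}\phi_k\,\phi'_{k'}\,\lambda_{a,S}\big(\{k,k'\}\setminus\{\bot\}\big).
\]
\noindent\hrulefill
\medskip

By Claim~\ref{cl:layers}(i), both $\hat\lambda_{a,S}$ and $2^{\ell+2}-\hat\lambda_{a,S}$ lie in $\K^3$. By Claim~\ref{cl:layers}(ii),
\begin{equation}\label{eq:vanish}
\hat\lambda_{a,S_\ell(u)}=0\quad\text{unless}\quad\pi_u>2^\ell\ \text{ and }\ \nu_a(u)>0 .
\end{equation}
Put
\[
\hat\psi^{<\ell}_{a,u}=\sum_{t<\ell}\hat\lambda_{a,S_t(u)},\qquad\hat\psi_{a,u}=\sum_{t\in\mathbb{Z}}\hat\lambda_{a,S_t(u)},\qquad\hat\psi_u=\sum_a\hat\psi_{a,u}.
\]
The terms vanish for large $t$ and are $O(2^t)$ as $t\to-\infty$. They lie in the finitely generated, and hence closed, cone $\K^3$. So the sums lie in $\K^3$, and linear functionals can be applied to them term by term.

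\begin{claim}\label{cl:transfer}
In every state $E$,
\begin{enumerate}
\item[(i)] $E[\hat\psi^{<\ell}_{a,u}]=\st{\psi^{<\ell}_{a,u}}\pm O(\eps2^\ell)$;
\item[(ii)] $E[\hat\psi_{a,u}]=\st{\psi_{a,u}}\pm O(\eps\pi_u)$;
\item[(iii)] $E[\hat\psi_{a,u}-\hat\psi_{a,v}]=\st{\psi_{a,u}-\psi_{a,v}}\pm O(\eps T_{uv})$.
\end{enumerate}
\end{claim}

\begin{proof}
Let $S=S_t(u)$. By \eqref{eq:theta}, the variable $z_{R,\theta}$ in the construction of $\hat\lambda_{a,S}$ has reference value $0$. Consider the run that consists of its test and the two selectors. If $z_{R,\theta}=1$ and there is no fault, the test finds a member of $R_{a,S}$, and then $\lambda_{a,S}(D)=0$ by Claim~\ref{cl:layers}(ii). So $E[\hat\lambda_{a,S}]$ is the expectation of $\lambda_{a,S}(D)$ in this run. By Corollary~\ref{cor:rule}(i), it equals $\st{\lambda_{a,S}}\pm O(\eps2^t)$.

The identity $\lambda_{a,S}=\psi^{<t+1}_{a,u}-\psi^{<t}_{a,u}$ uses at most three orders, and each of its three terms has norm $O(2^t)$. By Corollary~\ref{cor:rule}(ii),
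\[
E[\hat\lambda_{a,S_t(u)}]=\st{\psi^{<t+1}_{a,u}}-\st{\psi^{<t}_{a,u}}\pm O(\eps2^t).
\]
Summing over $t<\ell$ proves (i).

For (ii), both sides vanish if $\pi_u=0$. Otherwise take the least $\ell$ with $2^\ell\geq\pi_u$. Then $\hat\psi_{a,u}=\hat\psi^{<\ell}_{a,u}$ and $\psi_{a,u}=\psi^{<\ell}_{a,u}$. Apply (i) and Corollary~\ref{cor:rule}(ii).

For (iii), both sides vanish if $T_{uv}=0$. Otherwise take the least $\ell$ with $2^\ell\geq30\,T_{uv}$. The points $u$ and $v$ share all clusters of level at least $\ell$. Hence
\[
\hat\psi_{a,u}-\hat\psi_{a,v}=\hat\psi^{<\ell}_{a,u}-\hat\psi^{<\ell}_{a,v},\qquad(\psi_{a,u}-\psi_{a,v})=\psi^{<\ell}_{a,u}-\psi^{<\ell}_{a,v}.
\]
The second identity relates three statistics of norm $O(T_{uv})$ and uses at most three orders. Again apply (i) and Corollary~\ref{cor:rule}(ii).
\end{proof}

\subsection{The drop in potential}

Let $\sigma_k=U_k[k\in A]-L_k$. By the demand constraints,
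\[
X:=\sum_{i,j}\pE\big[x_{ij}(\hat\psi_j-\hat\psi_i)\big]=X_1+X_2,
\]
where
\[
X_1=\sum_jd_j\pE[\hat\psi_j]-\sum_{i\in A}U_i\pE[\hat\psi_i],\qquad X_2=\sum_{k\in F}\pE[\sigma_k\hat\psi_k].
\]
We write $\lesssim$ and $\gtrsim$ for inequalities that hold up to an additive error of $O(1/\log n)\,(c(\bar x)+W)$. By \eqref{eq:tree} and the choice of $\eps$, this covers any error of the form $O(m\eps)\,(T(\bar x)+T(g)+W)$.

Apply Claim~\ref{cl:transfer}(iii) and Claim~\ref{cl:lip}, with $H=1$, in the state conditioned on $x_{ij}$. The term of $X$ indexed by $i,j$ is at most $\bar x_{ij}(19c_{ij}+O(m\eps)T_{ij})$. By Lemma~\ref{lem:state} this holds also when $\bar x_{ij}=0$. Therefore
\begin{equation}\label{eq:upper}
X\lesssim19\,c(\bar x).
\end{equation}

We turn to the lower bound. For a client $j$, let $a_j$ be the least $a$ with $\nu_a(j)>0$, and let $H_j=[\Psi_{a_j,j}<\pi_j]$. When $H_j=0$ we have $\psi_{a,j}=\nu_a(j)\pi_j$ for all $a$. Let $\eta_j=\st{H_j}$ in the state $\pE$.

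\begin{claim}\label{cl:X1}
$X_1\gtrsim W-20\sum_jw_j\eta_j$.
\end{claim}

\begin{proof}
By \eqref{eq:slack} and \eqref{eq:vanish}, $\hat\psi_i=0$ for every $i\in A$ that $g$ does not saturate. Hence
\[
X_1=\sum_j\Big(e_j\pE[\hat\psi_j]+\sum_{i\in A}g_{ij}\pE[\hat\psi_j-\hat\psi_i]\Big).
\]
Since $\psi_{a,j}\geq(1-H_j)\nu_a(j)\pi_j$, Claim~\ref{cl:transfer}(ii) and Corollary~\ref{cor:rule}(ii) give
\[
\pE[\hat\psi_j]\geq(1-\eta_j-O(m\eps))\,\pi_j .
\]
Now let $g_{ij}>0$. For every $D$,
\[
(\psi_{a,j}-\psi_{a,i})\ \geq\ (1-H_j)\big(\nu_a(j)\pi_j-\nu_a(i)\pi_i\big)+H_j(\psi_{a,j}-\psi_{a,i}).
\]
The three statistics here use at most three orders. Each has norm at most $30c_{ij}$; for the middle one, note that $\nu_a(u)\pi_u=\psi_{a,u}(\varnothing)$. Apply Corollary~\ref{cor:rule}(ii) and sum over $a$. By Claims~\ref{cl:lip} and~\ref{cl:transfer}(iii), and since $\pi_j-\pi_i=c_{ij}$,
\[
\pE[\hat\psi_j-\hat\psi_i]\geq(1-\eta_j)c_{ij}-19\eta_jc_{ij}-O(m\eps)T_{ij}.
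\]
The claim follows from the definition of $w_j$.
\end{proof}

For $k\in F$, let $\hat\psi^\circ_k$ be the sum of the layers of $\hat\psi_k$ in which $k$ is not heavy, and define $G_k$ accordingly:
\[
\hat\psi^\circ_k=\sum_a\ \sum_{\ell:\ U_k2^\ell<\kappa_a}\hat\lambda_{a,S_\ell(k)},\qquad G_k=U_k\,\pE[\delta_k\hat\psi^\circ_k]\geq0 .
\]

\begin{claim}\label{cl:X2}
$X_2\gtrsim\sum_{k\in A}G_k-\sum_{k\in B}G_k$.
\end{claim}

\begin{proof}
Collecting the heavy facilities of each layer, we get
\[
X_2=\sum_{k\in F}\pE[\sigma_k\hat\psi^\circ_k]+\sum_{a,S}\pE\big[\hat\lambda_{a,S}\,\sigma(R_{a,S})\big].
\]
The capacity constraints say that $\sigma_k\geq U_k\delta_k$ for $k\in A$ and $\sigma_k\geq-U_k\delta_k$ for $k\in B$. So the first sum is at least $\sum_AG_k-\sum_BG_k$. It remains to show that the second sum is $\gtrsim0$.

Fix $a$ and a cluster $S$ of level $\ell$. Let $R$, $\beta$ and $\theta$ be as in the construction of $\hat\lambda=\hat\lambda_{a,S}$. Let $\partial S$ be the set of pairs $(i,j)$ with exactly one member in $S$. We have $-\sigma(R)=L(R)-U(A\cap R)$ and $\hat\lambda z_{R,\theta}=0$. So \eqref{eq:natural}, \eqref{eq:threshold} and \eqref{eq:theta} give
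\begin{equation}\label{eq:heavy}
-\pE[\hat\lambda\,\sigma(R)]\leq n^{-2}|\beta|\,\pE[\hat\lambda].
\end{equation}
Suppose first that $\beta\leq0$. The assignment $g$ shows that $d(S)\leq e(S)+g(\partial S)+U(A\cap S)$. Hence $|\beta|\leq e(S)+g(\partial S)+U(S\setminus R)$.

Suppose next that $\beta>0$. The constraints \eqref{eq:natural} imply $L(R)\leq d(S)+x(\partial S)$, and so
\[
-\pE[\hat\lambda\,\sigma(R)]\leq\pE[\hat\lambda\,x(\partial S)]-\beta\,\pE[\hat\lambda].
\]
Add $n^{-2}$ times this inequality to \eqref{eq:heavy}. The terms with $\beta$ cancel, and we obtain $-\pE[\hat\lambda\,\sigma(R)]\leq n^{-2}\pE[\hat\lambda\,x(\partial S)]$.

Since $2^{\ell+2}-\hat\lambda\in\K^3$, in both cases
\[
-\pE[\hat\lambda\,\sigma(R)]\leq n^{-2}\,2^{\ell+2}\big(\bar x(\partial S)+g(\partial S)+e(S)+U(S\setminus R)\big).
\]
Sum this over the clusters with $\hat\lambda_{a,S}\neq0$. A pair $(i,j)$ occurs only at levels with $2^\ell<30\,T_{ij}$, and at most twice per level. By \eqref{eq:vanish}, a client $j$ occurs only at levels with $2^\ell<\pi_j$. A facility $k$ lies in $S\setminus R$ only at levels with $U_k2^\ell<\kappa_a\leq25W$. These are geometric series, so the sum is $O(n^{-2})\,(T(\bar x)+T(g)+nW)$. Summing over the $m+1$ values of $a$ and using \eqref{eq:tree} proves the claim.
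\end{proof}

\begin{claim}\label{cl:open}
$G_k\leq(1+O(m\eps))\,\bar y_k\mu_k$ for every $k\in B$.
\end{claim}

\begin{proof}
If $\bar y_k=0$ or $\pi_k=0$, then $G_k=0$. Otherwise let $E$ be the state conditioned on $\delta_k=y_k$, and take the least $\ell$ with $U_k2^\ell\geq\mu_k$. By \eqref{eq:vanish}, a nonzero layer of $\hat\psi^\circ_k$ has a level $t$ with $U_k2^t<\mu_k$, so $t<\ell$. Thus $E[\hat\psi^\circ_k]\leq\sum_aE[\hat\psi^{<\ell}_{a,k}]$.

Run the reading of $k$ and the selectors of $\psi^{<\ell}_{a,k}$, of which there are at most two. In the state $E$ we have $k\in D$ with probability $1$. In that case
\[
\psi^{<\ell}_{a,k}(D)\leq\psi_{a,k}(D)\leq\nu_a(k)\min\{\pi_k,\kappa_a/U_k\}\leq\nu_a(k)\,\mu_k/U_k .
\]
By Corollary~\ref{cor:rule}(i) and Claim~\ref{cl:transfer}(i), $E[\hat\psi^{<\ell}_{a,k}]\leq(\nu_a(k)+O(\eps))\,\mu_k/U_k$. Now sum over $a$.
\end{proof}

The last claim shows that the closed facilities of $A$ pay for the loss that they cause.

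\begin{claim}\label{cl:close}
$20\sum_jw_j\eta_j\lesssim\sum_{k\in A}G_k+\sum_{k\in B}\bar y_k\mu_k$.
\end{claim}

\begin{proof}
Fix a client $j$ with $w_j>0$. Let $(\phi_k)$ be the selector for $\prec_{\kappa_{a_j},j}$, and let
\[
F_j=\{k\in F:\ \kappa_{a_j}/U_k+8c_{kj}<\pi_j\}.
\]
Then $\eta_j=\sum_{k\in F_j}\pE[\phi_k]$. Note that $\delta_k-\phi_k=\delta_k(1-\phi_k)\in\K^2$. In particular, $\pE[\phi_k]\leq\bar y_k$ for $k\in B$.

Let $k\in F_j$. Then $j\in N_k$, so $\gamma_k>0$. Also $\kappa_{a_j}/U_k<\pi_j-8c_{kj}\leq\pi_k$. Claim~\ref{cl:weights}(ii), applied with $u=j$ and with $u=k$, gives
\begin{equation}\label{eq:gamma}
\gamma_k\leq\kappa_{a_j}<U_k\pi_k,\qquad\text{and}\qquad\gamma_k\leq\kappa_a\ \text{ whenever }\nu_a(k)>0 .
\end{equation}
In particular $\gamma_k\leq\mu_k$. Let $\ell_k$ be the least integer with $U_k2^{\ell_k}\geq\gamma_k$. By \eqref{eq:vanish} and \eqref{eq:gamma}, every nonzero layer of $\sum_a\hat\psi^{<\ell_k}_{a,k}$ is a layer of $\hat\psi^\circ_k$. Since $\pE$ is nonnegative on $\K^5$,
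\begin{equation}\label{eq:gain}
G_k\geq U_k\sum_a\pE\big[\phi_k\,\hat\psi^{<\ell_k}_{a,k}\big].
\end{equation}

Suppose that $k\in F_j$ is the first element of a set $D$ in the order $\prec_{\kappa_{a_j},j}$. By the triangle inequality, every $k'\in D$ satisfies $\kappa_{a_j}/U_{k'}+8c_{k'k}\geq\kappa_{a_j}/U_k$. Multiplying by $\gamma_k/\kappa_{a_j}\leq1$, we get $\gamma_k/U_{k'}+8c_{k'k}\geq\gamma_k/U_k$. By \eqref{eq:gamma}, it follows that $\Psi_{a,k}(D)\geq\gamma_k/U_k$ whenever $\nu_a(k)>0$. Claim~\ref{cl:layers}(iii) then gives
\begin{equation}\label{eq:first}
\psi^{<\ell_k}_{a,k}(D)\geq\nu_a(k)\,\gamma_k/U_k\qquad\text{for all }a .
\end{equation}

Fix $a$ and consider the following run in the state $\pE$. Perform the selector $(\phi_k)$. If it returns some $k\in F_j\cap A$, continue with the at most two selectors of $\psi^{<\ell_k}_{a,k}$, and let $D'$ be the set that they find. Let $\iota_k$ be the probability that the first result is $k$ and the run is not coherent. By Lemma~\ref{lem:coherent}, $\sum_k\iota_k\leq6\eps$.

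Let $k\in F_j\cap A$. In the state conditioned on $\phi_k$, the number $\st{\psi^{<\ell_k}_{a,k}}$ is the conditional expectation of $\psi^{<\ell_k}_{a,k}(D')$ in this run, given that the first result is $k$. This value is always nonnegative. In a coherent run it equals $\psi^{<\ell_k}_{a,k}(D)$, and \eqref{eq:first} applies. Claim~\ref{cl:transfer}(i) in the conditioned state therefore gives
\[
\frac{U_k}{\gamma_k}\,\pE\big[\phi_k\,\hat\psi^{<\ell_k}_{a,k}\big]\geq(\nu_a(k)-O(\eps))\,\pE[\phi_k]-\iota_k .
\]
This holds trivially if $\pE[\phi_k]=0$. Sum over $k\in F_j\cap A$ and over $a$, and use \eqref{eq:gain}. Adding the terms with $k\in B$, for which $1\leq\mu_k/\gamma_k$, we obtain
\[
\eta_j\leq\sum_{k\in F_j\cap A}\frac{G_k}{\gamma_k}+\sum_{k\in F_j\cap B}\frac{\bar y_k\mu_k}{\gamma_k}+O(m\eps).
\]
Multiply by $20w_j$ and sum over $j$. For each $k$, the clients with $k\in F_j$ lie in $N_k$, and $20\,w(N_k)=\gamma_k$. The claim follows.
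\end{proof}

We now combine \eqref{eq:upper} with Claims~\ref{cl:X1}--\ref{cl:close} and Claim~\ref{cl:weights}(iii). The terms $G_k$ with $k\in A$ cancel, and
\[
19\,c(\bar x)\ \gtrsim\ W-2\sum_{k\in B}\bar y_k\mu_k\ \gtrsim\ \frac{78}{128}\,W-6\Pi .
\]
The hidden errors are $O(1/\log n)\,(c(\bar x)+W)$, with a constant that does not depend on $\Lambda$. Since $78/128>0.6$ and $n$ is large, \eqref{eq:W} gives
\[
19.2\,c(\bar x)\ \geq\ 0.6\,W-6\Pi\ \geq\ 0.6\,(W-128\,\Pi)\ =\ 0.6\,\val .
\]
This is \eqref{eq:goal}, and Lemma~\ref{lem:key} follows.\qed

\section{Discussion}

Our result concerns what compact linear programs can express. The polynomial bounding the size has large degree, and the factor $256$ is well above those of local search \cite{BGG12} and of round-or-cut \cite{Kao21}. We did not try to optimize either quantity. It would be interesting to know the smallest gap attainable at polynomial size.

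The relaxation uses the metric only through polynomially many orders and clusters. We do not know whether some constant-gap relaxation that ignores the metric can be separated in polynomial time. In particular, the separation question of \cite{ASS17} for their own relaxation remains open.

Sections~\ref{sec:power} and~\ref{sec:method} use almost nothing about facility location. Many round-or-cut algorithms need only an inequality indexed by the set of variables that are large at the current point. Selectors let one linear program compare a solution with every such set, so they may lead to compact relaxations for other problems of this type.

\end{document}
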